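\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\wn}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\oB}{\overline B}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}\medskip\par\noindent}

\begin{document}

\title{Classical solutions for the Euler--Riesz system with a vacuum boundary}
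\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the vacuum free boundary problem for the pressureless Euler system with a repulsive Riesz force more singular than the Coulomb force. Smooth solutions exist locally in time and are unique, and expanding ones are global. The proof carries a second-order commutator estimate of Choi and Jeong over from Fourier modes to orthogonal polynomials on the ball.
\end{abstract}

\section{Introduction}

\subsection{Main result}

This paper concerns the pressureless Euler--Riesz system for a gas filling a bounded moving domain $\Omega(t)\subset\R^d$:
\begin{equation}\label{eq:ER}
\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad \partial_tu+u\cdot\nabla u=-\nabla(g*\rho),\qquad g(x)=|x|^{-\alpha}.
\end{equation}
The density $\rho\ge0$ is extended by zero outside $\Omega(t)$, and $\partial\Omega(t)$ is transported by $u$. We take $d\ge1$ and $\max\{0,d-2\}<\alpha<d$, and we put
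\[
\mu=\frac{\alpha-d+2}{2}\in(0,1),\qquad B=\{a\in\R^d:|a|<1\},\qquad \phi(a)=1-|a|^2 .
\]

We call $(\Omega_0,\rho_0,u_0)$ \emph{admissible} if $\overline\Omega_0=X_0(\oB)$ for a smooth embedding $X_0$, if $u_0\in C^\infty(\overline\Omega_0)$, and if
\begin{equation}\label{eq:edge}
\rho_0=r_0^{\,\mu}\varrho_0,\qquad \varrho_0\in C^\infty(\overline\Omega_0),\quad \varrho_0\ge0,
\end{equation}
where $r_0$ is a smooth defining function of $\Omega_0$. Equivalently, $(\rho_0\circ X_0)|\det\nabla X_0|=\phi^\mu h$ for some non-negative $h\in C^\infty(\oB)$. Write $U_0=u_0\circ X_0$. A \emph{classical solution} is a family of embeddings $X\in C^2([0,T];C^\infty(\oB))$ with $(X,\partial_tX)|_{t=0}=(X_0,U_0)$ such that
\[
\Omega(t)=X(t,B),\qquad u\circ X=\partial_tX,\qquad (\rho\circ X)|\det\nabla X|=\phi^\mu h
\]
solve \eqref{eq:ER}. Such a solution is admissible at every time.

\begin{theorem}\label{thm:main}
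Let $\max\{0,d-2\}<\alpha<d$, and let $(\Omega_0,\rho_0,u_0)$ be admissible. In each of the following cases, \eqref{eq:ER} has a unique classical solution, and $X$ is smooth in $(t,a)$ up to $\partial B$.
\begin{enumerate}
\item (General data) The solution exists on $[0,T]$ for some $T>0$. Whenever it exists on $[0,T]$, so do the solutions with the same $h$ and with $(X_0,U_0)$ nearby in $C^\infty(\oB)$, and they depend smoothly on $(X_0,U_0)$.
\item (Expanding data of small mass) Suppose that $x\mapsto(1-\theta)x+\theta u_0(x)$ is an embedding of $\overline\Omega_0$ for every $\theta\in[0,1]$. For all small $\e>0$, the solution with data $(\Omega_0,\e^2\rho_0,u_0)$ is global.
\item (Nearly self-similar data of any mass) Let $h$ be a positive constant and let $c\in\R$. If $(X_0,U_0)$ is sufficiently close to $(a,ca)$ in $C^\infty(\oB)$, the solution is global.
\end{enumerate}
In Cases 2 and 3, $X(t)/(1+t)$ converges in $C^\infty(\oB)$ to an embedding as $t\to\infty$. In particular, $\nrm{\rho(t)}_{L^\infty}\lesssim(1+t)^{-d}$.
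\end{theorem}

\subsection{Previous works}

The system \eqref{eq:ER} is the monokinetic mean-field description of Newtonian particles with Riesz repulsion. Duerinckx and Serfaty \cite{Se} derived it under the assumption that a regular solution exists. Choi and Jeong \cite{CJ2} proved local well-posedness in Sobolev spaces for positive densities. Global solutions with small density and dispersive velocity, in the spirit of \cite{Gra}, were constructed by Danchin and Ducomet \cite{DD} and by Choi, Jung and Lee \cite{CJL}. The last paper is the closest to ours: it reaches the singular kernels considered here and allows vacuum. In these works the density is at least Lipschitz on $\R^d$. This excludes \eqref{eq:edge} as soon as $\varrho_0$ is non-zero somewhere on $\partial\Omega_0$, for then $\rho_0$ is only $C^\mu$.

More recent papers treat finite-energy and generalized solutions of the system with pressure \cite{CCCY,Ch}, and a viscous model with vacuum \cite{CDWZ}. To our knowledge, no well-posedness result was available for \eqref{eq:ER} with the boundary behaviour \eqref{eq:edge}, even for a short time.

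The formal endpoint $\mu=1$ is the \emph{physical vacuum} problem for the compressible Euler equations with pressure $\rho^2$. Its local theory is due to Coutand and Shkoller \cite{CS} and Jang and Masmoudi \cite{JM}; see also Ifrim and Tataru \cite{IT}. Global expanding solutions were obtained in \cite{HJ,SS,PHJ}, and we borrow from that literature the rescaling which turns expansion into damping. Theorem \ref{thm:main} is the non-local counterpart of these results. The weighted estimates in those papers rely on the Leibniz rule for the pressure, and they do not apply to $g*\rho$.

Our method comes from the work of Choi and Jeong \cite{CJ1} on the fractional porous medium flow. They avoid any lower bound on the density by keeping the $\rho$-weighted principal term, expanding a commutator to second order in the difference of two frequencies, and cancelling the first-order part by symmetry. We combine this with three classical ingredients. First, Riesz potentials on the ball preserve polynomials, after multiplication by the right weight \cite{PS,DKK}. Second, Glaeser's inequality \cite{Gl} controls the gradient of a non-negative coefficient, as in Oleinik's work on weakly hyperbolic equations \cite{Ol}. Third, we use the Nash--Moser theorem, as Lindblad \cite{Li} and Makino \cite{Ma} did for other fluids with a free boundary.

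\subsection{Remarks}

Some comments on the hypotheses are in order.

\medskip\noindent\textit{The exponent $\mu$.} A density behaving like $r_0^\beta$ at the boundary generally produces a non-smooth term of order $r_0^{\beta+2-2\mu}$ in the potential. This term is absent when $\beta-\mu$ is an integer, which is the transmission phenomenon studied in \cite{Gru}. Thus $\mu$ is the first positive exponent in this family. It is also the exponent of the fractional Barenblatt profile $\phi^\mu$ of \cite{BIK}, which generates the self-similar solutions in Case 3.

\medskip\noindent\textit{Vacuum inside the domain.} Nothing is assumed about the zero set of $\varrho_0$, and $\sqrt{\varrho_0}$ need not be smooth. The density may have a sharp edge on one part of the boundary, vanish faster on another part, and have holes. Every non-negative $\rho_0\in C_c^\infty(\R^d)$ is covered, with $\Omega_0$ a large ball.

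\medskip\noindent\textit{Scope.} We work in the smooth category and do not look for a sharp Sobolev index. The domain must be diffeomorphic to a ball. No symmetry or irrotationality is assumed, and Case 1 requires no smallness.

\section{Ideas and Proofs}

The force has order $2\mu$ as a function of $X$, so \eqref{eq:ER} is not an ordinary differential equation for the flow map. Moreover, $\rho$ is too rough for energy estimates in $H^s(\R^d)$ with $s$ large. Subsection \ref{sub:formal} explains informally what replaces these estimates. The proof in Subsection \ref{sub:proof} uses only the notation from that discussion.

\subsection{Formal discussion}\label{sub:formal}

Set $\nu=\mu-1$, so that $\alpha=d+2\nu$. We write $\brk{\cdot,\cdot}_\gamma$ and $\nrm{\cdot}_\gamma$ for the inner product and norm of $L^2(B,\phi^\gamma da)$, and we define
\[
\cD\xi=-\phi^{-\nu}\nabla\cdot(\phi^\mu\xi)=-\phi\,\nabla\cdot\xi+2\mu\,a\cdot\xi,\qquad\text{so that}\quad \brk{\nabla P,\xi}_\mu=\brk{P,\cD\xi}_\nu .
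\]
Up to harmless coefficients, the linearized equation is
\[
\partial_t\eta+\nabla Tq=0,\qquad \partial_tq=\cD(h\eta),
\]
where $T$ is the Riesz potential pulled back to $B$. We measure frequency by the degree of orthogonal polynomials on $B$, and call the corresponding first-order operator $N$. It commutes exactly with $\nabla$, with $\cD$, and with $T$ when $X(a)=a$. Differentiating the energy $\brk{hN^s\eta,N^s\eta}_\mu+\brk{TN^sq,N^sq}_\nu$ produces terms of two kinds.
\begin{itemize}
\item Principal terms: these are $\pm2\brk{\nabla TN^sq,hN^s\eta}_\mu$, and they cancel. For general $X$ the operator $T$ is almost diagonal in the degree, so its commutator with $N^s$ gains one derivative.
\item Sub-principal term: this is $2\brk{TN^sq,\cD[N^s,h]\eta}_\nu$. It contains $s$ derivatives of $\eta$, whereas the energy controls them only with the weight $\sqrt h$. We therefore have to extract the leading part of the commutator and show that it carries this weight.
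\end{itemize}

\begin{remark}
The sub-principal term is handled by the estimate
\begin{equation}\label{eq:key}
\nrm{N[N^s,h]\eta}_\mu\lesssim\nrm{\sqrt h\,N^s\eta}_\mu+\nrm{N^{s-1}\eta}_\mu\qquad(h\ge0),
\end{equation}
which is our version of the second-order commutator estimate in \cite[Remark 2.1]{CJ1}. The difference of two degrees takes the place of the difference of two Fourier variables. Weighted sums over the diagonals of an operator take the place of weighted $L^1$ norms of $\widehat\rho$.
\end{remark}

\subsection{Proof}\label{sub:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $h$ is fixed throughout. Implicit constants may depend on $d,\alpha,h$ and on the order of the norm being estimated. We write $\brk i=1+|i|$. Two auxiliary lemmas are stated along the way and proved at the end of the paper.

\step{Polynomials on the ball}
For $\gamma\in\{\nu,\mu\}$, let $\cV_n^\gamma$ be the space of polynomials of degree at most $n$ that are $\brk{\cdot,\cdot}_\gamma$-orthogonal to all polynomials of lower degree, and let $\pi_n$ be the projection onto it. Put
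\[
\Gamma(f,\tilde f)=\nabla f\cdot\nabla\tilde f-(a\cdot\nabla f)(a\cdot\nabla\tilde f),\qquad
\cL=-\Delta+\sum_{i,j}a_ia_j\partial_i\partial_j+(d+1+2\gamma)\,a\cdot\nabla .
\]
Integration by parts gives $\brk{\cL f,\tilde f}_\gamma=\int_B\Gamma(f,\tilde f)\phi^\gamma$. Since $\cL$ is symmetric and does not raise degrees, it equals $n(n+d+2\gamma)$ on $\cV_n^\gamma$ (see also \cite{DX}). Let $N$ be the operator equal to $n+\frac d2+\gamma$ on $\cV_n^\gamma$. Then $N^2=\cL+(\frac d2+\gamma)^2$ and $N\ge\alpha/2$. Vector fields are always expanded with $\gamma=\mu$, and the scalars $q,P$ with $\gamma=\nu$.

The operator $\cD$ raises degrees by at most one, so $\nabla$ maps $\cV_n^\nu$ into $(\cV_{n-1}^\mu)^d$. On these two spaces $N$ has the same eigenvalue. Using also $\phi|\nabla P|^2\le\Gamma(P,P)$ and duality, we get
\begin{equation}\label{eq:grad}
N\nabla=\nabla N,\qquad N\cD=\cD N,\qquad\nrm{\nabla P}_\mu\le\nrm{NP}_\nu,\qquad\nrm{\cD\xi}_\nu\le\nrm{N\xi}_\mu .
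\end{equation}

By a \emph{kernel} we mean a smooth function $\kappa(a,a',z)$ on $\oB\times\oB\times(\R^d\setminus\{0\})$ that is even and homogeneous of degree $-\alpha$ in $z$. We set
\[
T_\kappa q(a)=\int_B\kappa(a,a',a-a')\,q(a')\,\phi(a')^\nu\,da',\qquad a\in B .
\]

\begin{lemma}\label{lem:poly}
If the kernel $\kappa$ depends only on $z$, then $T_\kappa\cV_n^\nu\subset\cV_n^\nu$ for every $n$.
\end{lemma}

Let $\cH$ be the completion of the polynomials under
\[
\nrm q_{\cH}^2=\brk{T_gq,q}_\nu=c_{d,\alpha}\nrm{\phi^\nu q\,\mathbf 1_B}_{\dot H^\nu(\R^d)}^2,
\]
and let $\cH^*$ be its dual with respect to $\brk{\cdot,\cdot}_\nu$. By Lemma \ref{lem:poly}, the spaces $\cV_n^\nu$ are mutually orthogonal in $\cH$ and in $\cH^*$. The lemma also shows that $T_g1$ is constant, so Schur's test gives $\nrm q_\cH\lesssim\nrm q_\nu\lesssim\nrm q_{\cH^*}$. Hence
\begin{equation}\label{eq:gradH}
\nrm{\nabla P}_\mu\lesssim\nrm{NP}_{\cH^*},\qquad\nrm{\cD\xi}_\cH\lesssim\nrm{N\xi}_\mu .
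\end{equation}

Let $S$ be an operator on $L^2(\phi^\mu)$, or from $\cH$ to $\cH^*$. Its diagonals are $S_i=\sum_n\pi_{n+i}S\pi_n$ for $i\in\mathbb Z$. They satisfy $\nrm{S_i}\le\nrm S$, and we define
\[
\wn S_s=\sum_i\brk i^s\nrm{S_i}.
\]
For a function $\psi$ of two eigenvalues of $N$, the operator $S^\psi=\sum_iS_i\,\psi(N+i,N)$ obeys
\begin{equation}\label{eq:schur}
\nrm{S^\psi f}\le\sum_i\nrm{S_i}\,\nrm{\psi(N+i,N)f}.
\end{equation}
For an integer $s\ge1$ and $m,m+i>0$ we have $|(m+i)^s-m^s|\lesssim|i|m^{s-1}+|i|^s$. Thus \eqref{eq:schur} yields
\begin{equation}\label{eq:comm}
\begin{split}
\nrm{N^sSf}&\lesssim\wn S_0\nrm{N^sf}+\wn S_s\nrm f,\\
\nrm{[N^s,S]f}&\lesssim\wn S_1\nrm{N^{s-1}f}+\wn S_s\nrm f,\\
\nrm{N[N^s,S]f}&\lesssim\wn S_1\nrm{N^sf}+\wn S_{s+1}\nrm f .
\end{split}
\end{equation}

For nonlinear operations we need a second family of norms. A function on $\oB$ lifts to the sphere $\Sp^d$ through the projection $(a,a_{d+1})\mapsto a$, and $\nrm f_{(n)}$ denotes the $C^n$ norm of the lift. In the same way, functions on $\oB\times\oB$ lift to $\Sp^d\times\Sp^d$, and kernels lift to $\Sp^d\times\Sp^d\times\Sp^{d-1}$. Let
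\[
M_f(a,a')=\int_0^1\nabla f\big(a'+\theta(a-a')\big)\,d\theta .
\]

\begin{lemma}\label{lem:tame}
There is an integer $n_0=n_0(d,\alpha)$ such that the following holds for all integers $n\ge0$.
\begin{enumerate}
\item[(a)] For $\gamma\in\{\nu,\mu\}$, the norms $\nrm{N^nf}_\gamma$ define the usual topology of $C^\infty(\oB)$, and
\[
\nrm{N^nf}_\gamma+\nrm{\nabla f}_{(n)}+\nrm{M_f}_{(n)}\lesssim\nrm f_{(n+n_0)},\qquad\nrm f_{(n)}\lesssim\nrm{N^{n+n_0}f}_\gamma .
\]
\item[(b)] Multiplication by $f$ on $L^2(\phi^\mu)$ satisfies $\wn f_n\lesssim\nrm f_{(n+n_0)}$. The operator $T_\kappa:\cH\to\cH^*$ satisfies $\wn{T_\kappa}_n\lesssim\nrm\kappa_{(n+n_0)}$.
\item[(c)] For each smooth embedding $X$ of $\oB$ there is $c_X>0$ such that the operator
\[
T_Xq(a)=\int_Bg\big(X(a)-X(a')\big)q(a')\phi(a')^\nu\,da'
\]
satisfies $\brk{T_Xq,q}_\nu\ge c_X\nrm q_\cH^2$.
\end{enumerate}
\end{lemma}

\step{The equation on the ball}
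We use the terminology of Hamilton \cite{Ha}. A continuous map between graded Fr\'echet spaces is \emph{tame} if it locally satisfies $\nrm{\Phi(x)}_s\le C_s(1+\nrm x_{s+r})$ for all large $s$, with $r$ independent of $s$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. By Lemma \ref{lem:tame}(a), we may grade $C^\infty(\oB)$ by either family of norms.

Consider a compact family of embeddings. On a $C^1$ neighbourhood of it, $|X(a)-X(a')|\gtrsim|a-a'|$. There is also a cutoff $\chi$, equal to $1$ near the origin, such that $|M_X(a,a')z|\gtrsim|z|$ whenever $a-a'\in\operatorname{supp}\chi$. Then $T_X=T_{\kappa_X}$ with
\[
\kappa_X(a,a',z)=\chi(a-a')\,g\big(M_X(a,a')z\big)+\big(1-\chi(a-a')\big)\,g\big(X(a)-X(a')\big)\,|a-a'|^\alpha g(z).
\]
The map $X\mapsto\kappa_X$ is smooth tame. Indeed, it is a tame linear map followed by pointwise composition with a smooth function on a compact manifold. By Lemma \ref{lem:tame}(b) and \eqref{eq:comm},
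\[
\nrm{N^sT_\kappa q}_\nu\lesssim\nrm\kappa_{(n_0)}\nrm{N^sq}_\nu+\nrm\kappa_{(s+n_0)}\nrm q_\nu .
\]
Now $(g*\rho)\circ X=T_X(\phi h)$. Hence the potential is smooth up to the boundary from inside, and \eqref{eq:ER} becomes
\begin{equation}\label{eq:lag}
\partial_t^2X+\Pi(X)=0,\qquad\Pi(X)=J^{-\top}\nabla T_X(\phi h),\qquad J=\nabla X=(\partial_jX_i),
\end{equation}
where $\Pi$ is a smooth tame map.

Let us differentiate $\Pi$ in a direction $Y=J\xi$. The derivative of $T_X(\phi h)$ is
\[
\int_B\big(\xi(a)\cdot\nabla_a+\xi(a')\cdot\nabla_{a'}\big)g\big(X(a)-X(a')\big)\,(\phi^\mu h)(a')\,da'=\xi\cdot\nabla T_X(\phi h)+T_X\cD(h\xi).
\]
To justify this integration by parts, replace $g$ by $(|x|^2+\sigma)^{-\alpha/2}$ and let $\sigma\to0$. Dominated convergence gives the identity in distributions, and both sides are smooth. Since $\xi\cdot\nabla T_X(\phi h)=Y\cdot\Pi$, the terms containing $(\nabla Y)^\top\Pi$ cancel, and
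\begin{equation}\label{eq:DPi}
D\Pi(X)Y=J^{-\top}\big((\nabla\Pi)^\top Y+\nabla T_X\cD(h\xi)\big).
\end{equation}

To treat the three cases together, we multiply the density by $\e^2$ and set $\tau=\log(1+t)$ and $X=e^\tau Z(\tau)$. Primes on functions of $\tau$ denote $\partial_\tau$. Since $\Pi$ is homogeneous of degree $-\alpha-1$, the equation $\partial_t^2X+\e^2\Pi(X)=0$ is equivalent to
\begin{equation}\label{eq:Z}
Z''+Z'+\lambda\Pi(Z)=0,\qquad\lambda=\e^2e^{-\alpha\tau},\qquad Z(0)=X_0,\quad Z'(0)=U_0-X_0 .
\end{equation}
Let $I=[0,\tau_*]$ or $I=[0,\infty)$, and put $\delta=\min\{\frac12,\frac\alpha4\}$. Let $\cF\subset C^2(I;C^\infty(\oB))$ and $\cG\subset C(I;C^\infty(\oB))$ be the spaces of vector fields for which all the norms
\[
\nrm Z_{\cF,s}=\nrm{N^sZ(0)}_\mu+\sup_Ie^{\delta\tau}\big(\nrm{N^sZ'}_\mu+\nrm{N^sZ''}_\mu\big),\qquad
\nrm f_{\cG,s}=\sup_Ie^{\delta\tau}\nrm{N^sf}_\mu
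\]
are finite. Every $Z\in\cF$ extends continuously to the closure $\bar I$ of $I$ in $[0,\infty]$.

Fix $\e_*\in\R$, and fix $Z_*\in\cF$ such that $Z_*(\tau)$ is an embedding for all $\tau\in\bar I$. For $(Z,\e)$ near $(Z_*,\e_*)$ we study the linearized problem
\begin{equation}\label{eq:lin}
Y''+Y'+\lambda D\Pi(Z)Y=f,\qquad Y(0)=Y_0,\quad Y'(0)=Y_1 .
\end{equation}
From now on $J=\nabla Z$, $G=J^\top J$ and $T=T_Z$. By \eqref{eq:DPi}, the substitution $Y=J\xi$ turns \eqref{eq:lin} into
\begin{equation}\label{eq:sys}
\xi'=\eta,\qquad\eta'+\eta=-\lambda G^{-1}\nabla RTq-B_1\eta-B_0\xi+\tilde f,\qquad q=R\cD(h\xi),
\end{equation}
where $R=\mathrm{Id}$ and
\[
\tilde f=J^{-1}f,\qquad B_1=2J^{-1}J',\qquad B_0=J^{-1}(J''+J')+\lambda G^{-1}(\nabla\Pi)^\top J .
\]
For the construction of solutions we also allow $R=\pi_0+\dots+\pi_n$. This projection commutes with $N$ and has norm one on $\cH$ and on $\cH^*$.

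Put $A_s=1+\nrm Z_{\cF,s+r}$, where $r$ is a fixed, sufficiently large integer. We take the neighbourhood of $(Z_*,\e_*)$ so small that $A_1\lesssim1$, and from here on we allow constants to depend on it. Lemma \ref{lem:tame} and the tame bounds above give
\begin{equation}\label{eq:coef}
\begin{gathered}
\wn{G^{-1}}_s+\wn T_{s+1}\lesssim A_s,\qquad\wn{B_0}_s+\wn{B_1}_s\lesssim e^{-\delta\tau}A_s,\\
\nrm{G'}_{L^\infty}+\nrm{T'}_{\cH\to\cH^*}+\sqrt\lambda\lesssim e^{-\delta\tau}.
\end{gathered}
\end{equation}
After shrinking the neighbourhood, $G$ is uniformly positive and $\brk{Tq,q}_\nu\simeq\nrm q_\cH^2$. The last bound is uniform because $Z_*(\bar I)$ is compact and $X\mapsto T_X$ is continuous in the operator norm.

\step{A priori estimates}
Let $s\ge1$ be an integer, and let $(\xi,\eta)$ solve \eqref{eq:sys} with values in $C^\infty(\oB)$. We set
\[
|\eta|_s^2=\nrm{\sqrt h\,N^s\eta}_\mu^2+\nrm{N^{s-1}\eta}_\mu^2,\qquad
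E_s^2=\brk{hGN^s\eta,N^s\eta}_\mu+\nrm{N^{s-1}\eta}_\mu^2+\lambda\brk{TN^sq,N^sq}_\nu .
\]
Thus $E_s\simeq|\eta|_s+\sqrt\lambda\,\nrm{N^sq}_\cH$. Three kinds of terms have to be estimated, with constants independent of $R$.

\begin{itemize}
\item \emph{The commutator with $h$.} We prove \eqref{eq:key}, working with one component at a time. For $m,m+i>0$,
\[
\Big|(m+i)\big((m+i)^s-m^s\big)-\frac s2\big((m+i)^2-m^2\big)m^{s-1}\Big|\lesssim i^2m^{s-1}+|i|^{s+1}.
\]
This is Taylor's formula when $|i|\le m/2$. Otherwise each term on the left is $O(|i|^{s+1})$. With $w=N^{s-1}\eta$, it follows from \eqref{eq:schur} that
\begin{equation}\label{eq:second}
\Big\Vert N[N^s,h]\eta-\frac s2[N^2,h]w\Big\Vert_\mu\lesssim\wn h_{s+1}\nrm w_\mu .
\end{equation}
The extracted term is a differential operator, namely $[N^2,h]w=(\cL h)w-2\Gamma(h,w)$.

The lift of $h$ to $\Sp^d$ is smooth and non-negative, and its squared gradient is $\Gamma(h,h)$. Taylor's formula along great circles gives Glaeser's inequality $\Gamma(h,h)\lesssim h$. By Cauchy--Schwarz for $\Gamma$,
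\[
\nrm{\Gamma(h,w)}_\mu^2\lesssim\int_Bh\,\Gamma(w,w)\phi^\mu=\brk{h\cL w,w}_\mu-\frac12\brk{(\cL h)w,w}_\mu\le\brk{hN^2w,w}_\mu+C\nrm w_\mu^2 .
\]
We now symmetrize, as in \cite{CJ1}. The operator $hN^2-NhN$ contains a first-order part, but that part is antisymmetric. Indeed, $hN^2+N^2h-2NhN=[N,[N,h]]$, and so
\[
\brk{hN^2w,w}_\mu=\nrm{\sqrt h\,Nw}_\mu^2+\frac12\brk{[N,[N,h]]w,w}_\mu\le\nrm{\sqrt h\,Nw}_\mu^2+\frac12\wn h_2\nrm w_\mu^2 .
\]
Together with \eqref{eq:second}, this proves \eqref{eq:key}. By \eqref{eq:gradH}, we obtain
\begin{equation}\label{eq:est1}
\big|\brk{RTN^sq,\cD[N^s,h]\eta}_\nu\big|\lesssim\nrm{N^sq}_\cH\,|\eta|_s .
\end{equation}

\item \emph{The force.} Since $N$ commutes with $\nabla$ and $R$,
\[
N^sG^{-1}\nabla RTq=G^{-1}\nabla RTN^sq+\cR,\qquad\cR=G^{-1}\nabla R[N^s,T]q+[N^s,G^{-1}]\nabla RTq .
\]
By \eqref{eq:gradH}, \eqref{eq:comm} and \eqref{eq:coef},
\[
\nrm{\nabla R[N^s,T]q}_\mu+\nrm{N^{s-1}\nabla RTq}_\mu\lesssim\nrm{N^sq}_\cH+A_s\nrm q_\cH .
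\]
The case $s=1$ gives $\nrm{\nabla RTq}_\mu\lesssim\nrm{Nq}_\cH$. Applying \eqref{eq:comm} to $G^{-1}$, we conclude that
\begin{equation}\label{eq:est2}
\nrm\cR_\mu+\nrm{N^{s-1}G^{-1}\nabla RTq}_\mu\lesssim\nrm{N^sq}_\cH+A_s\nrm{Nq}_\cH .
\end{equation}

\item \emph{The lower-order terms.} The matrices $B_0,B_1$ commute with $\sqrt h$. Hence \eqref{eq:comm} and \eqref{eq:coef} give, for any vector field $v$,
\begin{equation}\label{eq:est3}
|B_0v|_s+|B_1v|_s\lesssim e^{-\delta\tau}\big(|v|_s+A_s|v|_1\big).
\end{equation}
\end{itemize}

\noindent We can now differentiate the energy. Since $q'=R\cD(h\eta)$,
\[
\brk{TN^sq,N^sq'}_\nu=\brk{\nabla RTN^sq,hN^s\eta}_\mu+\brk{RTN^sq,\cD[N^s,h]\eta}_\nu .
\]
After multiplication by $\lambda$, the first term on the right cancels the principal part of $\brk{hGN^s\eta',N^s\eta}_\mu$. With $F=\tilde f-B_1\eta-B_0\xi$, what remains is
\[
\begin{split}
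\tfrac12(E_s^2)'={}&-\brk{hGN^s\eta,N^s\eta}_\mu-\nrm{N^{s-1}\eta}_\mu^2-\tfrac\alpha2\lambda\brk{TN^sq,N^sq}_\nu\\
&+\lambda\brk{RTN^sq,\cD[N^s,h]\eta}_\nu-\lambda\brk{hG\cR,N^s\eta}_\mu-\lambda\brk{N^{s-1}G^{-1}\nabla RTq,N^{s-1}\eta}_\mu\\
&+\tfrac12\brk{hG'N^s\eta,N^s\eta}_\mu+\tfrac12\lambda\brk{T'N^sq,N^sq}_\nu+\brk{hGN^sF,N^s\eta}_\mu+\brk{N^{s-1}F,N^{s-1}\eta}_\mu .
\end{split}
\]
The first line is at most $-2\delta E_s^2$. In the second line, one factor $\sqrt\lambda$ goes with $q$ and the other is $O(e^{-\delta\tau})$. By \eqref{eq:coef} and \eqref{eq:est1}--\eqref{eq:est3},
\[
E_s'\le-2\delta E_s+Ce^{-\delta\tau}\big(E_s+|\xi|_s+A_s(E_1+|\xi|_1)\big)+C|\tilde f|_s .
\]

Let $y=e^{\delta\tau}E_s$ and $z(\tau)=\sup_{[0,\tau]}|\xi|_s$. Put $K_1=\sup e^{\delta\tau}|\tilde f|_1$, and for $s\ge2$ put $K_s=\sup e^{\delta\tau}|\tilde f|_s+A_s\sup(E_1+|\xi|_1)$. Since $A_1\lesssim1$, we have for every $s\ge1$
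\[
y'\le(-\delta+Ce^{-\delta\tau})\,y+C(z+K_s),\qquad z(\tau)\le z(0)+C\int_0^\tau e^{-\delta\sigma}y(\sigma)\,d\sigma .
\]
The first inequality gives $y(\tau)\lesssim y(0)+z(\tau)+K_s$. We insert this in the second and apply Gronwall's lemma with the integrable weight $e^{-\delta\sigma}$. This yields
\begin{equation}\label{eq:energy}
\sup_I\big(e^{\delta\tau}E_s+|\xi|_s\big)\lesssim E_s(0)+|\xi(0)|_s+K_s .
\end{equation}

We use \eqref{eq:energy} first with $s=1$, to bound $K_s$, and then with general $s$. The initial energy is controlled by \eqref{eq:gradH}, and $\xi''$ is estimated from \eqref{eq:sys} and \eqref{eq:est2}. Returning to $Y=J\xi$, we find an integer $r_1$, independent of $s$, such that
\begin{equation}\label{eq:tame}
\nrm Y_{\cF,s}\lesssim D_{s+r_1}+\big(1+\nrm Z_{\cF,s+r_1}\big)D_{r_1},\qquad
D_s=\nrm f_{\cG,s}+\nrm{N^sY_0}_\mu+\nrm{N^sY_1}_\mu .
\end{equation}
The same constants are valid on every subinterval $[0,\tau_1]$ of $I$.

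\step{Existence and uniqueness}
We begin with the linear problem. When $R=\pi_0+\dots+\pi_n$, the system \eqref{eq:sys} is a linear ordinary differential equation with bounded coefficients in the domain of each $N^s$. It therefore has a solution on $I$ with values in $C^\infty(\oB)$. The bounds above are uniform in $n$, and $N^{-1}$ is compact. By the Arzel\`a--Ascoli theorem, a subsequence converges locally in $\tau$ to a solution with $R=\mathrm{Id}$. So \eqref{eq:lin} has a solution in $\cF$, which is unique by \eqref{eq:tame}.

Next we recall the Nash--Moser theorem \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}.
\begin{quote}
Let $\cP$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. Suppose that $D\cP(x)$ is bijective for every $x$, and that $(x,k)\mapsto D\cP(x)^{-1}k$ is continuous and tame. Then $\cP$ is locally invertible, and its local inverses are smooth tame.
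\end{quote}
We apply it near $(Z_*,\e_*)$ to
\[
\cP(Z,\e)=\big(Z''+Z'+\lambda\Pi(Z),\ Z(0),\ Z'(0),\ \e\big),\qquad
\cP:\cF\times\R\to\cG\times C^\infty(\oB)\times C^\infty(\oB)\times\R .
\]
These spaces are tame. Indeed, the spectral projections of $N$ onto the intervals $[e^k,e^{k+1})$ identify each function space with a tame direct summand of a space of exponentially decreasing sequences in a Banach space. The map $\cP$ is smooth tame, because $\Pi$ is smooth tame, $\bar I$ is compact and $\alpha\ge\delta$.

Inverting $D\cP$ amounts to solving \eqref{eq:lin}, after the term coming from the variation of $\e$ has been moved into $f$. The inverse is tame by \eqref{eq:tame}. It is continuous by \eqref{eq:tame} and the identity $L^{-1}-\tilde L^{-1}=L^{-1}(\tilde L-L)\tilde L^{-1}$. We arrive at the following conclusion.
\begin{quote}
$(*)$ Suppose that $Z_*\in\cF$ solves \eqref{eq:Z} with $\e=\e_*$ and consists of embeddings on $\bar I$. Then for all nearby $(X_0,U_0,\e)$, problem \eqref{eq:Z} has a solution in $\cF$ which consists of embeddings on $\bar I$ and depends smoothly on $(X_0,U_0,\e)$.
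\end{quote}

\medskip\noindent\textit{Case 1.} Take $I=[0,\log2]$, $\e_*=0$ and $Z_*=e^{-\tau}X_0$, which describes a gas at rest. For small $\e>0$, $(*)$ provides a solution $\tilde X$ of $\partial_t^2\tilde X+\e^2\Pi(\tilde X)=0$ on $[0,1]$ with data $(X_0,\e U_0)$. Then $X(t)=\tilde X(t/\e)$ solves \eqref{eq:lag} on $[0,\e]$ with data $(X_0,U_0)$. The assertion about nearby data is $(*)$ with $\e_*=1$.

\medskip\noindent\textit{Case 2.} Take $I=[0,\infty)$, $\e_*=0$ and $Z_*=e^{-\tau}X_0+(1-e^{-\tau})U_0$. By hypothesis, $Z_*(\tau)$ is an embedding for all $\tau\in[0,\infty]$, so $(*)$ applies.

\medskip\noindent\textit{Case 3.} The function $\phi$ is the sum of a constant and a radial element of $\cV_2^\nu$. The radial elements of $\cV_2^\nu$ form a line. The operator $T_g$ is positive and commutes with orthogonal transformations, so Lemma \ref{lem:poly} shows that $T_g\phi$ is a constant plus a positive multiple of $\phi$. Hence $X=\ell(t)a$ solves \eqref{eq:lag} if $\ddot\ell=c_1\ell^{-\alpha-1}$, for a certain $c_1>0$.

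Take $\ell(0)=1$ and $\dot\ell(0)=c$. Since $\frac12\dot\ell^2+\frac{c_1}\alpha\ell^{-\alpha}$ is conserved, $\ell$ is global and bounded below, and $\dot\ell$ increases to a positive limit. Thus $\zeta=\ell/(1+t)$ is bounded below and has a positive limit. The equation $\zeta''+\zeta'=c_1e^{-\alpha\tau}\zeta^{-\alpha-1}$ then gives $|\zeta'|+|\zeta''|\lesssim e^{-\delta\tau}$. So $(*)$ applies with $I=[0,\infty)$, $\e_*=1$ and $Z_*=\zeta a$.

\medskip
In Cases 2 and 3, $X(t)/(1+t)=Z(\tau)$ converges to the embedding $Z(\infty)$. The decay of $\rho$ follows from $|\det\nabla X|\simeq(1+t)^d$. In all cases, smoothness in time follows by differentiating \eqref{eq:lag}.

It remains to prove uniqueness. Since \eqref{eq:lag} is autonomous, it suffices to show that two solutions $Z$ and $Z+Y$ of \eqref{eq:Z} with the same data agree for a short time. The difference $Y$ solves \eqref{eq:lin} with zero data and
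\[
f=-\lambda\big(\Pi(Z+Y)-\Pi(Z)-D\Pi(Z)Y\big).
\]
For small $\tau$, Taylor's formula gives $\nrm{N^{1+r_1}f}_\mu\lesssim\nrm{N^{r_2}Y}_\mu^2$ for some fixed $r_2$. By \eqref{eq:tame} with $s=1$ and interpolation,
\[
\sup_{[0,\tau_1]}\nrm Y_\mu\le C\sup_{[0,\tau_1]}\nrm{N^{r_2}Y}_\mu^2\le C\sup_{[0,\tau_1]}\nrm Y_\mu\ \sup_{[0,\tau_1]}\nrm{N^{2r_2}Y}_\mu ,
\]
where $C$ is independent of the small number $\tau_1$. The last factor tends to zero with $\tau_1$, so $Y$ vanishes near $\tau=0$.
\end{proof}

\noindent We close with the two auxiliary lemmas. The first is classical for $\kappa=g$ \cite{PS,DKK}. We need it for all even kernels, and we obtain it by integrating along chords.

\begin{proof}[Proof of Lemma \ref{lem:poly}]
Put $\beta=1+2\nu\in(-1,1)$. For $x\in(-1,1)$ and an integer $j\ge0$, let
\[
P_j(x)=\int_{-1}^1|y-x|^{-\beta}(1-y^2)^\nu y^j\,dy,\qquad\Phi(z)=z^j(z-x)^{-\beta}(z-1)^\nu(z+1)^\nu,
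\]
with principal branches. Since $2\nu-\beta=-1$, the function $\Phi$ extends holomorphically to $\mathbb C\setminus[-1,1]$. For $|z|>1$ it equals $z^{j-1}(1-x/z)^{-\beta}(1-z^{-2})^\nu$.

The boundary values of $\Phi$ from above and below are the integrand of $P_j$ multiplied by $e^{\pm i\pi\nu}$ on $(x,1)$, and by $e^{\mp i\pi(1+\nu)}$ on $(-1,x)$. On both intervals the jump is $2i\sin(\pi\nu)$ times the integrand. The singularities are integrable, so we may collapse a large circle onto $[-1,1]$. This shows that $-\pi^{-1}\sin(\pi\nu)P_j(x)$ is the coefficient of $w^j$ in $(1-xw)^{-\beta}(1-w^2)^\nu$. Therefore $P_j$ is a linear combination of the monomials $x^{j-2k}$, $0\le2k\le j$.

Now let $q$ be a polynomial of degree at most $n$. Since $\kappa$ is even, polar coordinates centred at $a$ give
\[
T_\kappa q(a)=\frac12\int_{\Sp^{d-1}}\kappa(\omega)\int_{-\ell}^\ell|y-x|^{-\beta}(\ell^2-y^2)^\nu\,q(b+y\omega)\,dy\,d\omega,
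\]
where $x=a\cdot\omega$, $b=a-x\omega$ and $\ell^2=1-|b|^2$. Write $q(b+y\omega)=\sum_jq_j(b,\omega)y^j$, where $q_j$ has degree at most $n-j$ in $b$. The inner integral equals $\sum_jq_j(b,\omega)\,\ell^jP_j(x/\ell)$. Each $\ell^jP_j(x/\ell)$ is a combination of the terms $x^{j-2k}(1-|b|^2)^k$, so it is a polynomial of degree at most $j$ in $a$. Thus $T_\kappa$ does not raise degrees. It is also symmetric for $\brk{\cdot,\cdot}_\nu$, and hence it preserves each $\cV_n^\nu$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tame}]
Below, $c$ denotes exponents that depend only on $d$ and $\alpha$.

\medskip\noindent(a) A polynomial $p$ of degree at most $j$ satisfies
\begin{equation}\label{eq:markov}
\nrm p_{(n)}+\nrm{N^np}_\gamma\lesssim\brk j^n\nrm p_{L^\infty(B)},\qquad
\nrm{\nabla p}_{L^\infty(B)}\lesssim j^2\nrm p_{L^\infty(B)},\qquad
\nrm p_{L^\infty(B)}\lesssim\brk j^c\nrm p_\gamma .
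\end{equation}
The bounds on $\nrm p_{(n)}$ and on $\nabla p$ are the inequalities of Bernstein and Markov. The last bound follows from Markov's inequality, which shows that $|p|\ge\frac12\nrm p_{L^\infty}$ on a ball of radius $\gtrsim\brk j^{-2}$ contained in $B$. Also, $M_p$ is a polynomial of degree at most $j$ on $\oB\times\oB$ and is bounded by $\nrm{\nabla p}_{L^\infty}$. Bernstein's inequality on $\Sp^d\times\Sp^d$ applies to it.

The lift of $f$ is even in $a_{d+1}$, and so are its spherical harmonic components. Since $a_{d+1}^2=1-|a|^2$, the component of degree $j$ is the lift of a polynomial $f_j$ of degree at most $j$. It satisfies
\begin{equation}\label{eq:decay}
\nrm{f_j}_{L^\infty}\lesssim\brk j^{d-n}\nrm f_{(n)}\qquad\text{for every }n .
\end{equation}
Applying \eqref{eq:markov} to each term of $f=\sum_jf_j$ gives the first estimate in (a). Applying it to $f=\sum_j\pi_jf$ gives the second. It also gives $\nrm{\nabla^kf}_{L^\infty}\lesssim\nrm{N^{2k+n_0}f}_\gamma$, which identifies the topology.

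\medskip\noindent(b) Call $S$ \emph{$j$-banded} if $S_i=0$ for $|i|>j$. In that case $\wn S_n\lesssim\brk j^{n+1}\nrm S$. Multiplication by a polynomial of degree at most $j$ is symmetric and raises degrees by at most $j$, so it is $j$-banded. With \eqref{eq:decay}, this proves the bound on $\wn f_n$.

For the second bound we use two standard facts. First, if $\kappa$ depends only on $z$, then $|\widehat\kappa(\zeta)|\lesssim\nrm\kappa_{C^l(\Sp^{d-1})}|\zeta|^{2\nu}$ for some $l=l(d)$. Therefore
\[
\nrm{T_\kappa}_{\cH\to\cH^*}\lesssim\nrm\kappa_{C^l(\Sp^{d-1})}.
\]
Second, since $0<-\nu<\min\{1,d/2\}$, Lipschitz functions supported in a fixed ball are multipliers of $\dot H^{-\nu}(\R^d)$. By duality, $\nrm{pq}_\cH\lesssim\nrm p_{W^{1,\infty}(B)}\nrm q_\cH$.

Expand a general kernel in orthonormal spherical harmonics in its first two variables:
\[
\kappa(a,a',z)=\sum_{k,k'}p_k(a)\,p_{k'}(a')\,\kappa_{kk'}(z),\qquad T_\kappa=\sum_{k,k'}p_k\,T_{\kappa_{kk'}}\,p_{k'} .
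\]
Only even harmonics occur, so each $p_k$ is a polynomial on $B$, of degree $j_k$ say. Put $j=j_k+j_{k'}$. There are at most $C\brk j^c$ pairs $(k,k')$ with a given $j$. For each of them and every $m$,
\[
\nrm{p_k}_{W^{1,\infty}}\nrm{p_{k'}}_{W^{1,\infty}}\lesssim\brk j^c,\qquad
\nrm{\kappa_{kk'}}_{C^l(\Sp^{d-1})}\lesssim\brk j^{-m}\nrm\kappa_{(m+l)} .
\]
By Lemma \ref{lem:poly}, the operator $p_kT_{\kappa_{kk'}}p_{k'}$ is $j$-banded. By the two facts above, its norm from $\cH$ to $\cH^*$ is $\lesssim\brk j^{c-m}\nrm\kappa_{(m+l)}$. Taking $m-n$ to be a large fixed integer and summing proves (b). The series also converges pointwise to the integral defining $T_\kappa q$, because $T_g1$ is bounded.

\medskip\noindent(c) Let $\sigma$ be the push-forward of the measure $\phi^\nu q\,da$ under $X$. Then $\brk{T_Xq,q}_\nu=c_{d,\alpha}\nrm\sigma_{\dot H^\nu}^2$. Given $\psi\in C_c^\infty(\R^d)$, the Sobolev inequality gives $\nrm\psi_{H^{-\nu}(B)}\lesssim\nrm\psi_{\dot H^{-\nu}(\R^d)}$. The domain $X(B)$ is smooth, so $\psi\circ X^{-1}$ has a smooth compactly supported extension $\tilde\psi$ with $\nrm{\tilde\psi}_{H^{-\nu}(\R^d)}\le C_X\nrm\psi_{\dot H^{-\nu}(\R^d)}$. Hence
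\[
\Big|\int_B\psi\,q\,\phi^\nu\,da\Big|=\Big|\int\tilde\psi\,d\sigma\Big|\le C_X\nrm\sigma_{\dot H^\nu}\nrm\psi_{\dot H^{-\nu}} .
\]
Taking the supremum over $\psi$ gives $\nrm q_\cH\le C_X\nrm\sigma_{\dot H^\nu}$, which is (c).
\end{proof}

\end{document}
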